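\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{THM}{Theorem}
\newtheorem{COND}{Condition}
\newtheorem{LEM}{Lemma}[section]
\newtheorem{PRP}[LEM]{Proposition}
\newtheorem{COR}[LEM]{Corollary}
\newtheorem{REM}[LEM]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\nconn}{\nleftrightarrow}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\kur}{kur}
\DeclareMathOperator{\Geo}{Geo}

\begin{document}
\title{On the random-cluster model\\ in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
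We prove that the Simon, Lebowitz, Griffiths--Hurst--Sherman and tree-graph
inequalities hold for the random-cluster model on every finite graph, for every
real cluster weight $q\in[1,2]$. For these $q$ the susceptibility therefore
diverges at the critical point in every dimension. For each $q\in[1,2)$ we then
show that the phase transition is \emph{continuous} and has the mean-field
exponents $\gamma=\beta=1$, $\delta=2$ of percolation. This holds for the
nearest-neighbour model in sufficiently high dimensions, and for sufficiently
spread-out models in dimensions $d>6$.

We also show that large near-critical clusters of the spread-out model converge
to integrated super-Brownian motion when the interaction range tends to
infinity, however slowly.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Above an upper critical dimension, the large critical clusters of many lattice
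models are expected to behave like critical branching random walk, and so to
rescale to super-Brownian motion. Holmes and Perkins \cite{HP} found conditions
under which this extends to the set of visited sites and to the one-arm
probability, and checked them for models including the voter model and lattice
trees. For Bernoulli percolation, mean-field behaviour goes back to Hara and
Slade \cite{HS}, and the scaling limit and one-arm asymptotics have recently
been obtained \cite{BH,CCFK,CCHS}.

All of these results use some form of independence or repulsion between
different parts of a cluster. The random-cluster model with $q>1$ is the basic
example in which the different parts attract each other. The attraction can
destroy critical behaviour altogether, and in high dimensions it is predicted
to do so exactly when $q>2$. For $1<q<2$ the model is predicted to behave like
percolation. The usual methods do not apply in this range. The van den
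Berg--Kesten inequality fails, there is no spin or random current
representation, and reflection positivity fails \cite{Bis}. Here we prove a
correlation inequality that replaces these tools, and use it to establish the
predicted behaviour. We first define the objects involved.

\subsubsection*{\emph{The random-cluster model}}

Let $H=(V,E)$ be a finite graph, possibly with loops and multiple edges, with a
coupling $K_e\ge0$ on each edge. For $q\ge1$ the random-cluster measure on
$\{0,1\}^E$ is
\[
\P_H(\omega)=\frac1{Z_H}\,q^{k(\omega)}\prod_{e\in E}\big(e^{qK_e}-1\big)^{\omega(e)},
\]
where $k(\omega)$ is the number of components of the graph of open edges. The
cases $q=1$ and $q=2$ correspond to percolation and the Ising model. As far as
connections are concerned, two parallel edges act as one edge carrying the sum
of their couplings. We write $\cC(x)$ for the open cluster of $x$, and
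$\tau_H(x,y)=\P_H(x\conn y)$. For $A\subset V$, the graph $H-A$ is obtained by
deleting the vertices of $A$. We set $\tau_{H-A}(x,y)=0$ if $x$ or $y$ is in
$A$. The following facts can be found in \cite[Chapter 3]{Gri}.

\begin{PRP}\label{prop:basic}
(a) Increasing functions are positively correlated under $\P_H$ (the FKG
inequality), and $\P_H$ is stochastically increasing in each coupling. In
particular $\tau_{H-A}$ is decreasing in $A$.\\
(b) Conditioning on an edge being closed (open) gives the measure on the graph
with that edge deleted (contracted). Given $\cC(x)=A$, the configuration on
$H-A$ has law $\P_{H-A}$.
\end{PRP}

Now let $d\ge2$, and let $\cN$ be a finite symmetric generating set of $\Z^d$
that does not contain the origin $o$. Put $J=\1_{\cN}/|\cN|$. We join $x$ and
$y$ when $y-x\in\cN$, and give each edge the coupling $\beta/|\cN|$. The
\emph{nearest-neighbour model} has $\cN=\{x:\|x\|_1=1\}$, and the
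\emph{spread-out model} has $\cN=\{x:0<\|x\|_\infty\le L\}$.

For a box $\Lambda$ let $\P_\Lambda$ be the measure on the induced subgraph.
These measures can be coupled so that, as $\Lambda\uparrow\Z^d$, the
configurations increase to a sample of the \emph{free measure} $\P_\beta$.
Write $\cC=\cC(o)$, and define the two-point function, susceptibility and
triangle diagram by
\[
G_\beta(x)=\P_\beta(o\conn x),\qquad \chi(\beta)=\E_\beta|\cC|,\qquad
T(\beta)=(J*G_\beta*G_\beta*G_\beta)(o).
\]
Each is an increasing limit of finite-volume quantities, and so is
non-decreasing and left-continuous in $\beta$. Let $\Lambda^h$ be the box
together with an extra vertex $g$, joined to every site by an edge of coupling
$h\ge0$. The \emph{magnetisation} is the increasing limit
\[
M(\beta,h)=\lim_{\Lambda\uparrow\Z^d}\tau_{\Lambda^h}(o,g).
\]

\subsubsection*{\emph{The phase transition}}

Let $\theta^0(\beta)=\P_\beta(|\cC|=\infty)$. Let $\theta^1(\beta)$ be the same
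probability under the \emph{wired measure}, the limit obtained by identifying
all sites outside $\Lambda$. Put
$\beta_c=\inf\{\beta:\theta^1(\beta)>0\}\in(0,\infty)$. Part (a) below is in
\cite[Chapters 4 and 5]{Gri}. Part (b) is the sharpness theorem of
Duminil-Copin, Raoufi and Tassion \cite{DRT}.

\begin{PRP}\label{prop:known}
Let $q\ge1$.\\
(a) If $\beta<\beta'$ then
$\theta^0(\beta)\le\theta^1(\beta)\le\theta^0(\beta')$. If $\theta^1(\beta)=0$
then the free and wired measures agree at $\beta$.\\
(b) For $\beta<\beta_c$, $G_\beta$ decays exponentially. There is a $c>0$ such
that $\theta^1(\beta_c+t)\ge ct$ for all small $t>0$.
\end{PRP}

The transition is called \emph{continuous} if $\theta^1(\beta_c)=0$. A
long-standing conjecture \cite[Chapter 6]{Gri} says that it is continuous for
$q<Q(d)$ and discontinuous for $q>Q(d)$, where $Q(d)=2$ for $d\ge6$. The
threshold is $4$ on the square lattice \cite{DGHMT,DST} and $2$ on the complete
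graph \cite{BGJ}. For integer $q\ge3$ the transition is discontinuous when the
dimension or the range is large \cite{BC,GM}. For $q=2$ the nearest-neighbour
transition is continuous \cite{ADS}. For $q=1$ continuity in high dimensions
follows from \cite{BA,HS}, and the recent preprint \cite{OAI} treats all
dimensions. We know of no earlier proof of continuity, or even of
$\chi(\beta_c)=\infty$, for any $q\in(1,2)$ and $d\ge3$.

\subsubsection*{\emph{Super-Brownian motion}}

Let $\N_x$ be the canonical measure of super-Brownian motion $(X_t)$ started
from $x\in\R^d$, with branching rate, diffusion parameter and killing rate all
equal to one. Put $\bar X=\int_0^\infty X_t\,dt$. This is an element of the
space $\mathcal M_F(\R^d)$ of finite measures, with the weak topology. Let
$\rho$ be the law of Brownian motion at an independent exponential time of mean
one, so that $\hat\rho(k)=(1+|k|^2/2)^{-1}$. For bounded continuous
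$\psi\ge0$, the function $u(x)=\N_x[1-e^{-\bar X(\psi)}]$ satisfies
\begin{equation}\label{eq:loglaplace}
u=\rho*(\psi-u^2/2);
\end{equation}
see \cite[Chapter II]{LG} and \cite[Sections II.5 and II.7]{Per}. For
$\psi\equiv c$ this gives $u\equiv\sqrt{1+2c}-1$. Hence $\bar X(1)$ has density
$(2\pi t^3)^{-1/2}e^{-t/2}$ under $\N_o$.

\section{Statement of main results}\label{sec:main}

\textbf{From now on $q\in[1,2]$, and $s=q-1$.} Our first two theorems need no
further hypotheses. The high-dimensional results use conditions on $J$, which
we verify for the two models above.

\subsection{Conditions}

For a symmetric probability measure $P\ne\delta_0$ on a Euclidean space, let
\[
\sigma^2(P)=\int|x|^2\,dP,\qquad \kur(P)=\sigma^{-4}(P)\int|x|^4\,dP.
\]
For a homomorphism $\Pi:\Z^d\to\Z^7$ and $f:\Z^d\to\R_+$, put
$f^\Pi(z)=\sum_{x:\Pi x=z}f(x)$. This operation commutes with convolution.

\begin{COND}\label{cond:proj}
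There is a homomorphism $\Pi:\Z^d\to\Z^7$ such that\\
(i) for each signed permutation $U$ of the coordinates of $\Z^7$, there is a
group automorphism $\tilde U$ of $\Z^d$ with $\tilde U\cN=\cN$ and
$\Pi\tilde U=U\Pi$;\\
(ii) $J^\Pi\ne\delta_0$ and $\kur(J^\Pi)\le20$.
\end{COND}

Our small parameter is $\lambda=\sum_zJ^\Pi(z)^2$. Note that
$\lambda\ge1/|\cN|$. Below, $\lambda_0>0$ is an absolute constant determined by
the proofs.

\begin{COND}\label{cond:small}
$\lambda\le\lambda_0$.
\end{COND}

\begin{COND}\label{cond:smaller}
$q<2$ and $\lambda\le(2-q)\lambda_0$.
\end{COND}

\subsection{Main results}

Everything rests on the following inequalities. For $q=2$, parts (a), (b) and
(c) are forms of the inequalities of Simon \cite{Sim}, Lebowitz \cite{Leb}, and
Griffiths, Hurst and Sherman \cite{GHS}. For $q=1$ all four are classical, and
(d) is due to Aizenman and Newman \cite{AN}.

\begin{THM}[Correlation inequalities]\label{thm:ineq}
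Let $H$ be a finite graph with arbitrary couplings, and let $\tau=\tau_H$.
\begin{itemize}
\item[(a)] For every set of vertices $W$,
\[
\tau(x,y)\le\tau_{H-W}(x,y)+\sum_{w\in W}\tau(x,w)\tau(w,y).
\]
\item[(b)] For every edge $e=\{u,v\}$,
\[
\partial\tau(x,y)/\partial K_e\le\tau(x,u)\tau(v,y)+\tau(x,v)\tau(u,y).
\]
\item[(c)] If the edges $e,e'$ are incident to $g$, then
$\partial^2\tau(x,g)/\partial K_e\partial K_{e'}\le0$.
\item[(d)] $\P_H(x\conn y,\ x\conn z)\le\sum_u\tau(x,u)\tau(u,y)\tau(u,z)$.
\end{itemize}
\end{THM}

The restriction $q\le2$ is sharp. On a single edge
$\tau=K+\frac{q-2}2K^2+O(K^3)$, so (c) fails for every $q>2$.

The next result shows that, in every dimension, the free measure at $\beta_c$
has infinite susceptibility and does not have exponential decay.

\begin{THM}[Divergence of the susceptibility]\label{thm:diverge}
For every $d\ge2$ and every $\cN$, we have
$\chi(\beta)\ge(\beta_c-\beta)^{-1}$ for $\beta<\beta_c$. Moreover
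$\sum_{w\in W}G_{\beta_c}(w)\ge1$ for every finite set $W$ that separates $o$
from infinity.
\end{THM}

In high dimensions the first bound is nearly attained.

\begin{THM}[Triangle condition]\label{thm:triangle}
Assume Conditions \ref{cond:proj} and \ref{cond:small}. There is an absolute
constant $C_1$ such that $T(\beta_c)\le C_1\lambda\le1/2$ and
\[
\frac1{\beta_c-\beta}\le\chi(\beta)\le\frac1{(1-C_1\lambda)(\beta_c-\beta)},
\qquad 0\le\beta<\beta_c.
\]
\end{THM}

Our principal result describes the transition at and above $\beta_c$. We write
$\asymp$ for two-sided bounds with constants that may depend on the model.

\begin{THM}[Continuity and critical exponents]\label{thm:cont}
Assume Conditions \ref{cond:proj} and \ref{cond:smaller}.
\begin{itemize}
\item[(a)] $\theta^1(\beta_c)=0$, and the free and wired measures agree at
$\beta_c$.
\item[(b)] There is an absolute constant $C$ such that for all $t,h\ge0$,
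\[
M(\beta_c+t,h)\le C\Big(\frac t{2-q}+\sqrt{\frac h{2-q}}\Big).
\]
\item[(c)] For $t,h\in(0,1]$ and $n\ge1$,
\[
\theta^1(\beta_c+t)\asymp t,\qquad M(\beta_c,h)\asymp h^{1/2},\qquad
\P_{\beta_c}(|\cC|\ge n)\asymp n^{-1/2}.
\]
\end{itemize}
\end{THM}

For $\beta<\beta_c$ define a correlation length $r$ and the rescaled cluster
$X^\beta$ by
\[
r^2=\frac1{d\chi(\beta)}\sum_x|x|^2G_\beta(x),\qquad
X^\beta=\frac1{\chi(\beta)^2}\sum_{x\in\cC}\delta_{x/r}.
\]

\begin{THM}[Convergence to super-Brownian motion]\label{thm:sbm}
Fix $d>6$. Take any sequence of spread-out models with parameters
$(L,q,\beta)$ such that $q\in[1,2]$, $\beta<\beta_c$, $L\to\infty$ and
$\chi(\beta)\to\infty$. Then for every $\epsilon>0$,
\[
\chi(\beta)\,\P_\beta\big(X^\beta\in\cdot\,,\ X^\beta(1)>\epsilon\big)
\longrightarrow\N_o\big(\bar X\in\cdot\,,\ \bar X(1)>\epsilon\big)
\]
weakly as finite measures on $\mathcal M_F(\R^d)$.
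\end{THM}

No relation between $L$ and $\chi(\beta)$ is assumed, so $\beta$ may be
arbitrarily close to $\beta_c$. The limit does not depend on $q$. It remains to
say when the conditions hold.

\begin{THM}[Spread-out and nearest-neighbour models]\label{thm:models}
There is an absolute constant $C$ such that the following hold.
\begin{itemize}
\item[(a)] The spread-out model with $d>6$ satisfies Condition \ref{cond:proj}
with $\lambda\le2(2L+1)^{-7}$. Hence Theorem \ref{thm:triangle} applies if
$L\ge C$, and Theorem \ref{thm:cont} applies if $q<2$ and
$L\ge C(2-q)^{-1/7}$.
\item[(b)] The nearest-neighbour model with $d\ge C$ satisfies Condition
\ref{cond:proj} with $\lambda=O(d^{-1/2})$. Hence Theorem \ref{thm:triangle}
applies if $d\ge C$, and Theorem \ref{thm:cont} applies if $q<2$ and
$d\ge C(2-q)^{-2}$.
\end{itemize}
\end{THM}

\subsection{Discussion on conditions and extensions}

Theorem \ref{thm:ineq} comes from one monotonicity property: the quantity
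$\tau(x,y)-\tau(x,g)\tau(g,y)$ decreases when an edge at $g$ is strengthened.
We prove this by deleting and contracting edges at $g$. The idea of reducing an
inequality to extreme values of an external field appears, for the Ising model,
in work of Ding, Song and Sun \cite{DSS}.

Given Theorem \ref{thm:ineq}, the differential inequalities for $\chi$ are
those of Aizenman and Newman \cite{AN}. That such inequalities can replace the
lace expansion, by way of an effective random walk built from $G_\beta$, is the
idea of Duminil-Copin, Markar, Panis and Slade \cite{DMPS}; see also \cite{DP}.
We follow their strategy, in a self-contained Fourier form that aims only at
the triangle diagram. The projection $\Pi$ lets us treat both models at once.
The passage from $\beta<\beta_c$ to $\beta\ge\beta_c$ is an extrapolation
argument of the kind used in \cite{AF,BA}.

Our results leave three things open. First, the range or dimension required in
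Theorem \ref{thm:cont} grows as $q\uparrow2$. The constants in part (b) must
blow up, since the Ising exponents are different \cite{AF}, but we expect that
Condition \ref{cond:small} suffices for every $q<2$. Secondly, Theorem
\ref{thm:diverge} does not give $\theta^1(\beta_c)=0$ in low dimensions.
Thirdly, Theorem \ref{thm:sbm} is a long-range limit, in the spirit of
\cite{DuP}, and concerns only the mass of the cluster. We conjecture that for
fixed large $L$ and $1<q<2$ the critical cluster converges as a set, with
one-arm probability asymptotic to a multiple of the inverse square of the
radius, as in \cite{CCFK,HP}. We do not prove this.

Theorems \ref{thm:ineq}, \ref{thm:diverge} and \ref{thm:triangle} are proved in
Sections \ref{sec:ineq}, \ref{sec:chi} and \ref{sec:triangle}. Section
\ref{sec:sbm} estimates the Laplace functional of a cluster and deduces Theorem
\ref{thm:sbm}. The same estimate is used for Theorem \ref{thm:cont} in Section
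\ref{sec:cont}. Section \ref{sec:models}, which is independent of the others,
proves Theorem \ref{thm:models}.

\section{Correlation inequalities}\label{sec:ineq}

Fix a finite graph $H$ and a vertex $g$, which we call the root. For any
vertices $x,y,w$, not necessarily distinct and possibly equal to $g$, let
\[
\xi_x=\1(x\conn g),\qquad \zeta_{xy}=\1(x\conn y,\ x\nconn g),\qquad
\eta_{xy}=\1(x\conn y)=\zeta_{xy}+\xi_x\xi_y.
\]
Put $m_x=\E\xi_x$, $n_x=1+sm_x$ and $F_{xy}=\E\zeta_{xy}$, and define
\begin{align}
Y_{xy}&=\tau(x,y)-m_xm_y=F_{xy}+\Cov(\xi_x,\xi_y),\nonumber\\
\Psi_{xy}&=F_{xy}+s\Cov(\xi_x,\xi_y)=sY_{xy}+(1-s)F_{xy},\label{eq:Psi}\\
D_{w;xy}&=s\Cov(\xi_w,\eta_{xy})+\E[\zeta_{xw}\xi_y]+\E[\zeta_{yw}\xi_x].
\label{eq:D}
\end{align}
By the FKG inequality all these covariances are non-negative. The hypothesis
$q\le2$ will be used through the fact that $\Psi$ is a convex combination of
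$Y$ and $F$.

Let $H^w$ be the graph obtained by identifying $w$ with $g$. For any of the
quantities above, $\delta_w$ denotes its value on $H^w$ minus its value on $H$.

\begin{LEM}\label{lem:glue}
(a) For an edge $e=\{x,y\}$,
\[
\partial m_w/\partial K_e=D_{w;xy},\qquad
\partial\log Z_H/\partial K_e=1+s\tau(x,y).
\]
If $y=g$, these derivatives equal $\Psi_{xw}$ and $n_x$.\\
(b) $\delta_wm_x=\Psi_{xw}/n_w\ge0$, \ $\delta_w\tau(x,y)=D_{w;xy}/n_w$, \ and
$\delta_wF_{xy}\le0$. Also $Z_{H^w}/Z_H=n_w/q$.
\end{LEM}
\begin{proof}
(a) Increase $K_e$ by adding a parallel edge of small coupling $\epsilon$.
Summing over the state of the new edge multiplies the weight of a configuration
by $1+\epsilon(1+s\eta_{xy})+O(\epsilon^2)$. This gives the second formula and
the covariance term in the first. On $\{\eta_{xy}=0\}$ the new edge is open
with conditional probability $\epsilon+O(\epsilon^2)$. Opening it increases
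$\xi_w$ by $\zeta_{xw}\xi_y+\zeta_{yw}\xi_x$, which gives the other terms.

(b) Identifying $w$ with $g$ multiplies the weight of a configuration by $1$ if
$\xi_w=1$ and by $1/q$ otherwise, that is, by $(1+s\xi_w)/q$. So
$Z_{H^w}/Z_H=n_w/q$, and $\P_{H^w}$ has density $(1+s\xi_w)/n_w$ with respect
to $\P_H$. The identification changes $\xi_x$ to $\xi_x+\zeta_{xw}$, and
$\eta_{xy}$ to $\eta_{xy}+\zeta_{xw}\xi_y+\zeta_{yw}\xi_x$. The added terms
vanish when $\xi_w=1$, and the first two formulas follow.

The identification can only decrease $\zeta_{xy}$, so
$n_w\delta_wF_{xy}\le s\Cov(\xi_w,\zeta_{xy})$. Conditioning on $\cC(g)$ shows
that this covariance equals $\Cov(\xi_w,\tau_{H-\cC(g)}(x,y))$. The second
argument is a decreasing function of the configuration, so the covariance is
non-positive.
\end{proof}

Now define
\[
\Theta_{w;xy}=D_{w;xy}-m_x\Psi_{yw}-m_y\Psi_{xw}.
\]
By Lemma \ref{lem:glue}(b),
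\begin{equation}\label{eq:deltaY}
\frac{\Theta_{w;xy}}{n_w}
=\delta_w\tau(x,y)-m_x\delta_wm_y-m_y\delta_wm_x
=\delta_wY_{xy}+\delta_wm_x\,\delta_wm_y.
\end{equation}

\begin{PRP}\label{prop:key}
$\Theta_{w;xy}\le0$ for every finite rooted graph and all $w,x,y$.
\end{PRP}
\begin{proof}
We use induction on the number of edges. If no edge joins $g$ to another
vertex, then each $\xi_x$ is deterministic. In that case $\Psi=F$ and
$D_{w;xy}=F_{xw}m_y+F_{yw}m_x$, so $\Theta=0$.

Otherwise choose an edge $e=\{g,u\}$ with $u\ne g$, and let $\pi$ be the
probability that it is open. Let $H_0$ be $H$ with $e$ deleted, and let
$H_1=H_0^u$. The induction hypothesis applies to both graphs. For a quantity
$f$ with values $f^0$ on $H_0$ and $f^1$ on $H_1$, write $\delta f=f^1-f^0$ and
$\langle f\rangle=(1-\pi)f^0+\pi f^1$.

Conditioning on the state of $e$ gives $m_x=\langle m_x\rangle$. By the law of
total covariance it also gives
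\begin{align*}
\Psi_{yw}&=\langle\Psi_{yw}\rangle+s\pi(1-\pi)\,\delta m_y\,\delta m_w,\\
D_{w;xy}&=\langle D_{w;xy}\rangle+s\pi(1-\pi)\,\delta m_w\,\delta\tau(x,y).
\end{align*}
We also have
$\langle m_x\rangle\langle\Psi_{yw}\rangle
=\langle m_x\Psi_{yw}\rangle-\pi(1-\pi)\,\delta m_x\,\delta\Psi_{yw}$.
Substituting these identities, and those with $x$ and $y$ exchanged, we obtain
\begin{align}
\Theta_{w;xy}=\langle\Theta_{w;xy}\rangle
&+\pi(1-\pi)\big[\delta m_x\,\delta\Psi_{yw}+\delta m_y\,\delta\Psi_{xw}\big]
\nonumber\\
&+s\pi(1-\pi)\,\delta m_w\big[\delta\tau(x,y)-m_x\delta m_y-m_y\delta m_x\big].
\label{eq:step}
\end{align}
We claim that each of the three terms on the right is non-positive. For the
first this is the induction hypothesis.

For the second, recall from Lemma \ref{lem:glue}(b) that $\delta m\ge0$ and
$\delta F\le0$. By \eqref{eq:deltaY} and the induction hypothesis on $H_0$,
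also $\delta Y\le0$. Since $0\le s\le1$, \eqref{eq:Psi} gives
$\delta\Psi\le0$.

For the third, $m_x\ge m_x^0$ and $m_y\ge m_y^0$. So by \eqref{eq:deltaY} the
last bracket in \eqref{eq:step} is at most $\Theta^0_{u;xy}/n^0_u\le0$.
\end{proof}

\begin{COR}\label{cor:mono}
Adding an edge at $g$, or increasing the coupling of such an edge, does not
increase $F_{xy}$, $Y_{xy}$ or $\Psi_{xy}$. Consequently
\begin{align}
Y_{xy}&\le\tau_{H-g}(x,y),\label{eq:Ybound}\\
\Psi_{xy}&\le s\,\tau_{H-g}(x,y)+(1-s)F_{xy}\le\tau_{H-g}(x,y).
\label{eq:Psibound}
\end{align}
\end{COR}
\begin{proof}
In the notation of the last proof,
$F_{xy}=F^0_{xy}+\pi\delta F_{xy}\le F^0_{xy}$. By \eqref{eq:deltaY},
\[
Y_{xy}=Y^0_{xy}+\pi\,\Theta^0_{u;xy}/n^0_u-\pi^2\delta m_x\,\delta m_y
\le Y^0_{xy}.
\]
The claim for $\Psi$ follows from \eqref{eq:Psi}. Increasing a coupling is the
same as adding a parallel edge. When all edges at $g$ are removed, both
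$F_{xy}$ and $Y_{xy}$ equal $\tau_{H-g}(x,y)$.
\end{proof}

We next explore $\cC(g)$ one edge at a time. Order the edges and put
$A_0=\{g\}$. At step $t\ge0$, let $e_t$ be the first unexamined edge with
exactly one endpoint in $A_t$, and let $w_t$ be its other endpoint. Reveal its
state $\omega_t$. Put $A_{t+1}=A_t\cup\{w_t\}$ if $\omega_t=1$, and
$A_{t+1}=A_t$ otherwise. When no such edge is left, $A_t=\cC(g)$ and we stop.
Sums over $t$ run over the steps performed. Let $\cF_t$ be generated by the
states revealed before step $t$, and put
\[
\pi_t=\P(\omega_t=1\mid\cF_t),\qquad m_y(t)=\E[\xi_y\mid\cF_t].
\]

\begin{LEM}\label{lem:explore}
(a) $m_y(t+1)-m_y(t)=(\omega_t-\pi_t)d_t(y)$, where $d_t(y)$ is
$\cF_t$-measurable and $0\le d_t(y)\le\tau_H(w_t,y)$.\\
(b) $\E\sum_t\pi_t\1(w_t=u)=\tau_H(g,u)$ for $u\ne g$.\\
(c) $\pi_t\le qK_{e_t}$ and
$\pi_td_t(y)\ge K_{e_t}\E[\zeta_{w_ty}\mid\cF_t]$.
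\end{LEM}
\begin{proof}
Let $H'$ be obtained from $H$ by deleting $e_0,\dots,e_t$ and identifying $A_t$
with the root. Primes will denote quantities on $H'$. Given $\cF_t$ and
$\omega_t$, the unexamined edges have law $\P_{H'}$ if $\omega_t=0$, and law
$\P_{(H')^{w_t}}$ if $\omega_t=1$. By Lemma \ref{lem:glue}(b), the identity in
(a) holds with $d_t(y)=\Psi'_{w_ty}/n'_{w_t}$. By \eqref{eq:Psibound} this is
at most $\tau_{H-A_t}(w_t,y)\le\tau_H(w_t,y)$.

Part (b) holds because $\sum_t\omega_t\1(w_t=u)=\xi_u$.

For (c), put $K=K_{e_t}$ and $v=e^{qK}-1$. Lemma \ref{lem:glue}(b) gives
$\pi_t/(1-\pi_t)=vn'_{w_t}/q\le v$. Hence $\pi_t\le1-e^{-qK}\le qK$, and
\[
\pi_td_t(y)=(1-\pi_t)\frac vq\,\Psi'_{w_ty}\ge K(1-\pi_t)F'_{w_ty}.
\]
Finally $(1-\pi_t)F'_{w_ty}=\E[\zeta_{w_ty}\mid\cF_t]$, since
$\zeta_{w_ty}=1$ forces $\omega_t=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ineq}]
(a) For $W=\{g\}$ this is \eqref{eq:Ybound}. In general delete the vertices of
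$W$ one at a time, and use Proposition \ref{prop:basic}(a) to bound each
product by its value on $H$.

(b) Take $g=y$. By Lemma \ref{lem:glue}(a) and Proposition \ref{prop:key},
\begin{equation}\label{eq:Kderiv}
\partial m_x/\partial K_e\le\Psi_{xu}m_v+\Psi_{xv}m_u.
\end{equation}
Now apply \eqref{eq:Psibound}.

(c) If $e=\{u,g\}$ then $\partial m_x/\partial K_e=\Psi_{xu}$, which is
non-increasing in $K_{e'}$ by Corollary \ref{cor:mono}.

(d) Take $g=x$. By orthogonality of martingale increments and Lemma
\ref{lem:explore},
\[
\Cov(\xi_y,\xi_z)=\E\sum_t\pi_t(1-\pi_t)d_t(y)d_t(z)
\le\sum_{u\ne x}\tau(x,u)\tau(u,y)\tau(u,z).
\]
Adding $m_ym_z$ supplies the term $u=x$.
\end{proof}

\section{The susceptibility}\label{sec:chi}

This section applies to every $d\ge2$ and every $\cN$.

\begin{LEM}\label{lem:riccati}
For $\beta<\beta_c$ and $0\le t<1/\chi(\beta)$, we have pointwise
\begin{align}
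G_{\beta+t}&\le\sum_{k\ge0}t^k\,G_\beta*(J*G_\beta)^{*k},\label{eq:riccati}\\
G_{\beta+t}-G_\beta&\le t\,G_{\beta+t}*J*G_{\beta+t}.\label{eq:increment}
\end{align}
\end{LEM}
\begin{proof}
Fix a box $\Lambda$. Let $\mathbf A(t)$ be the matrix $\tau_\Lambda(x,y)$ at
$\beta+t$, and let $\mathbf J$ be the matrix $J(y-x)$, both indexed by
$\Lambda$. Theorem \ref{thm:ineq}(b) says that
$\mathbf A'\le\mathbf{AJA}$ entrywise. Integrating and letting
$\Lambda\uparrow\Z^d$ gives \eqref{eq:increment}.

The series $\mathbf B(t)=\sum_kt^k\mathbf A(0)(\mathbf{JA}(0))^k$ converges for
$t<1/\chi(\beta)$ and solves $\mathbf B'=\mathbf{BJB}$. The difference
$\mathbf D=\mathbf B-\mathbf A$ satisfies $\mathbf D(0)=0$ and
$\mathbf D'\ge\mathbf{DJB}+\mathbf{AJD}$. The matrices
$\mathbf A,\mathbf B,\mathbf J$ have non-negative entries. So Gr\"onwall's
inequality, applied to the largest negative part of an entry, gives
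$\mathbf D\ge0$. Letting $\Lambda\uparrow\Z^d$ gives \eqref{eq:riccati}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diverge}]
Summing \eqref{eq:riccati} over $\Z^d$ gives
\begin{equation}\label{eq:chiupper}
1/\chi(\beta+t)\ge1/\chi(\beta)-t,\qquad 0\le t<1/\chi(\beta).
\end{equation}
By Proposition \ref{prop:known}(a), $\chi=\infty$ above $\beta_c$. Hence
$\beta+1/\chi(\beta)\le\beta_c$, which is the first claim. In particular
$\chi(\beta_c)=\infty$.

Suppose that $a=\sum_{w\in W}G_{\beta_c}(w)<1$. Then $o\notin W$. Let $S$ be
the finite component of $o$ in the complement of $W$. At $\beta_c$, put
$\chi^*=\max_x\sum_y\tau_\Lambda(x,y)$. Theorem \ref{thm:ineq}(a), applied with
the sets $(x+W)\cap\Lambda$, gives $\chi^*\le|S|+a\chi^*$. So
$\chi(\beta_c)\le|S|/(1-a)$, a contradiction.
\end{proof}

For a bound in the other direction, define
\[
V_\Lambda(\beta)=\sum_{u,v,y\in\Lambda}J(v-u)\,
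\P_\Lambda(o\conn u,\ v\conn y,\ o\nconn v).
\]

\begin{LEM}\label{lem:lower}
For $\beta<\beta_c$,
\begin{equation}\label{eq:V}
\liminf_{\Lambda\uparrow\Z^d}V_\Lambda(\beta)\ge(1-T(\beta))\chi(\beta)^2.
\end{equation}
For $\beta\le\beta'<\beta_c$,
\begin{equation}\label{eq:chiboth}
(1-T(\beta'))(\beta'-\beta)\le\frac1{\chi(\beta)}-\frac1{\chi(\beta')}
\le\beta'-\beta.
\end{equation}
\end{LEM}
\begin{proof}
Write $\tau=\tau_\Lambda$. The probability in the definition of $V_\Lambda$
equals $\E_\Lambda[\1(u\in\cC)\tau_{\Lambda-\cC}(v,y)]$. By parts (a) and (d)
of Theorem \ref{thm:ineq}, it is at least
\begin{align*}
&\tau(o,u)\tau(v,y)-\sum_w\P_\Lambda(u,w\in\cC)\tau(v,w)\tau(w,y)\\
&\qquad\ge\tau(o,u)\tau(v,y)
-\sum_{z,w}\tau(o,z)\tau(z,u)\tau(z,w)\tau(v,w)\tau(w,y).
\end{align*}
Multiply by $J(v-u)$ and sum over $u,v,y$. The first term converges to
$\chi^2$, and the second is at most $\chi^2T$. This proves \eqref{eq:V}.

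The upper bound in \eqref{eq:chiboth} follows from \eqref{eq:chiupper}. It
shows that $\chi$ is locally Lipschitz on $[0,\beta_c)$. Dropping the
covariance in \eqref{eq:D} and using Lemma \ref{lem:glue}(a) gives
$\partial_\beta\sum_y\tau_\Lambda(o,y)\ge V_\Lambda$. By Fatou's lemma,
$\chi(\beta')-\chi(\beta)\ge\int_\beta^{\beta'}(1-T)\chi^2$. So
$-(1/\chi)'\ge1-T$ almost everywhere, and the lower bound follows.
\end{proof}

In particular $\chi$ maps $[0,\beta_c)$ continuously onto $[1,\infty)$. Since
$\chi(0)=1$, we also have $\beta\ge1-1/\chi(\beta)$.

\section{The triangle condition}\label{sec:triangle}

In this section we prove Theorem \ref{thm:triangle}. For $\beta<\beta_c$, and
for a probability measure $P$ and a number $R\ge1$, define the probability
measures
\[
P_\beta=J*G_\beta/\chi(\beta),\qquad
\Geo_R(P)=\sum_{k\ge1}R^{-1}(1-1/R)^{k-1}P^{*k}.
\]
The second is the law of a sum of a geometric number, of mean $R$, of
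independent steps with law $P$. When $T$ is small, multiplying $\chi$ by $R$
has nearly the effect of applying $\Geo_R$ to $P_\beta$.

\begin{LEM}\label{lem:onestep}
Let $\beta<\beta_c$, $R\ge1$, $\beta'=\beta+(1-1/R)/\chi(\beta)$ and
$\kappa=RT(\beta')$. Then $\beta'<\beta_c$,
\[
\chi(\beta')\ge R\chi(\beta)/(1+\kappa),\qquad\text{and}\qquad
P_{\beta'}\le(1+\kappa)\Geo_R(P_\beta).
\]
\end{LEM}
\begin{proof}
Theorem \ref{thm:diverge} gives $\beta'<\beta_c$, and the bound on
$\chi(\beta')$ follows from \eqref{eq:chiboth}. By \eqref{eq:riccati},
$J*G_{\beta'}\le R\chi(\beta)\Geo_R(P_\beta)$. Divide by $\chi(\beta')$.
\end{proof}

\begin{LEM}\label{lem:kurt}
Let $P,P'$ be symmetric probability measures with $\kur(P)\le K$ and
$P'\le(1+\kappa)\Geo_R(P)$. Put $K'=(1+\kappa)(K/R+6)$. Then
\[
1-\sqrt{\kappa K'}\le\frac{\sigma^2(P')}{R\sigma^2(P)}\le1+\kappa,\qquad
\int|x|^4dP'\le K'R^2\sigma^4(P).
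\]
In particular, if $K=20$ and $\kappa\le10^{-3}$, then $\kur(P')\le40$ when
$R\ge1$, and $\kur(P')\le20$ when $R\ge4$.
\end{LEM}
\begin{proof}
Let $\sigma=\sigma(P)$ and $Q=\Geo_R(P)$. The measure $P^{*k}$ has second
moment $k\sigma^2$, and fourth moment at most $(kK+3k(k-1))\sigma^4$. The
geometric law has second factorial moment at most $2R^2$. So $Q$ has second
moment $R\sigma^2$, and fourth moment at most $(K/R+6)R^2\sigma^4$. This gives
both upper bounds.

The positive measure $(1+\kappa)Q-P'$ has mass $\kappa$ and fourth moment at
most $K'R^2\sigma^4$. By Cauchy--Schwarz its second moment is at most
$\sqrt{\kappa K'}R\sigma^2$, which gives the lower bound. The last assertion
follows by evaluating $K'/(1-\sqrt{\kappa K'})^2$.
\end{proof}

Below, hats denote Fourier transforms. Integrals over the torus
$(\R/2\pi\Z)^7$, and the measure $|\cdot|$ of its subsets, refer to normalised
Haar measure.

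\begin{LEM}\label{lem:fourier}
Let $P$ be a probability measure on $\Z^7$ that is invariant under signed
permutations and has $\kur(P)\le20$. Let $\alpha=1-\hat P$. There is an
absolute constant $C$ such that
\[
|\{\alpha<t\}|\le Ct^{7/2}\,|\{\alpha<1/2\}|,\qquad 0<t\le1/2.
\]
\end{LEM}
\begin{proof}
We may assume $t\le1/4$. Let $\sigma=\sigma(P)$. The covariance matrix of $P$
is $(\sigma^2/7)I$, and $x^2/2-x^4/24\le1-\cos x\le x^2/2$. Therefore
\begin{equation}\label{eq:quad}
\sigma^2|k|^2/28\le\alpha(k)\le1/100\qquad\text{for }k\in\R^7,\
|k|\le1/(5\sigma).
\end{equation}
Also $\sqrt\alpha$ is even and subadditive, because $\sqrt{2\alpha(k)}$ is the
$L^2(P)$ norm of $e^{ik\cdot x}-1$.

Let $B\subset\R^7$ be the ball of radius $1/(10\sigma)$ about $0$, and put
$B_k=\{k'\in B:\alpha(k+k')<t\}$. If $B_k$ is non-empty, then
$\sqrt{\alpha(k)}<1/2+1/10$, and so $\alpha(k)<1/2$. If $k',k''\in B_k$, then
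$\alpha(k'-k'')<4t$, and \eqref{eq:quad} gives
$|k'-k''|\le\sqrt{112t}/\sigma$. Hence
\[
\mathrm{vol}(B_k)\le Ct^{7/2}\,\mathrm{vol}(B)\,\1(\alpha(k)<1/2).
\]
By Fubini's theorem, the integral of the left side over the torus is
$\mathrm{vol}(B)\,|\{\alpha<t\}|$.
\end{proof}

We will control the growth of $T$ by the projected square diagram
\[
S(\beta)=\big(J*J*G_\beta^{*4}\big)^\Pi(0)
=\int(\hat J^\Pi)^2(\hat G_\beta^\Pi)^4.
\]
It is non-decreasing, and $S(0)=\lambda$. Since $f(o)\le f^\Pi(0)$ for
$f\ge0$, \eqref{eq:increment} gives
\begin{equation}\label{eq:TS}
T(\beta')-T(\beta)\le3(\beta'-\beta)S(\beta')
\end{equation}
whenever $0\le\beta'-\beta<1/\chi(\beta)$.

\begin{LEM}\label{lem:square}
Assume Condition \ref{cond:proj}. Let $\beta,\beta'$ be as in Lemma
\ref{lem:onestep} with $R\ge4$, and suppose that $\kur(P_\beta^\Pi)\le20$. Then
$S(\beta')\le C_0\sqrt R\,S(\beta)$ for an absolute constant $C_0$.
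\end{LEM}
\begin{proof}
By Condition \ref{cond:proj}(i), $P_\beta^\Pi$ is invariant under signed
permutations. Put $\chi=\chi(\beta)$, $\alpha=1-\hat P^\Pi_\beta$ and
$I=(\hat J^\Pi)^2(\hat G_\beta^\Pi)^4$. Insert \eqref{eq:riccati} in the
real-space formula for $S(\beta')$, and then pass to Fourier space. This gives
\[
S(\beta')\le\int I\,\big(R^{-1}+(1-R^{-1})\alpha\big)^{-4}.
\]
The set $\{\alpha\ge1/2\}$ contributes at most $16S(\beta)$.

On $\{\alpha<1/2\}$ we have $\hat J^\Pi\hat G^\Pi_\beta>\chi/2$. As
$|\hat J^\Pi|\le1$ and $|\hat G^\Pi_\beta|\le\chi$, it follows that
$\chi^4/16\le I\le\chi^4$ on this set. Split it into $\{\alpha<1/R\}$ and the
pieces where $2^i/R\le\alpha<2^{i+1}/R$. By Lemma \ref{lem:fourier} its
contribution is at most
\[
C\chi^4|\{\alpha<1/2\}|\sum_{i\ge0}(2^i/R)^{7/2-4}
\le C'\sqrt R\,S(\beta).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:triangle}]
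Fix $R\ge4$ so large that $C_0\sqrt R\le(R/2)^{3/4}$. Put
\[
C_1=3(R/2)^{3/4}\sum_{i\ge0}(R/2)^{-i/4},
\]
and require that $RC_1\lambda_0\le10^{-3}$. Define $\beta_0=0$ and
$\beta_{n+1}=\beta_n+(1-1/R)/\chi(\beta_n)$. We show by induction that
\begin{equation}\label{eq:induct}
\kur(P^\Pi_{\beta_n})\le20,\qquad \chi(\beta_n)\ge(R/2)^n,\qquad
S(\beta_n)\le\lambda(R/2)^{3n/4}.
\end{equation}
For $n=0$ this is Condition \ref{cond:proj}(ii). Suppose that it holds up to
$n$. Lemma \ref{lem:square} gives the bound on $S(\beta_{n+1})$. Since
$T(0)=J(o)=0$, \eqref{eq:TS} then gives
\[
T(\beta_{n+1})\le3\sum_{i=0}^nS(\beta_{i+1})/\chi(\beta_i)\le C_1\lambda.
\]
So Lemma \ref{lem:onestep} applies with $\kappa\le10^{-3}$, and gives the bound
on $\chi(\beta_{n+1})$. Projecting its second conclusion by $\Pi$ and using
Lemma \ref{lem:kurt} gives the bound on the kurtosis. This proves
\eqref{eq:induct}.

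As $\chi(\beta_n)\to\infty$, Proposition \ref{prop:known}(b) implies
$\beta_n\uparrow\beta_c$. By left-continuity, $T(\beta_c)\le C_1\lambda$.
Finally let $\beta'\uparrow\beta_c$ in \eqref{eq:chiboth}.
\end{proof}

\begin{REM}\label{rem:kurt}
\emph{Suppose also that $\kur(J)\le20$. The same induction, without the
projection, gives $\kur(P_{\beta_n})\le20$ for all $n$. Any
$\beta\in[\beta_n,\beta_{n+1})$ has the form $\beta_n+(1-1/R')/\chi(\beta_n)$
with $1\le R'<R$. So Lemmas \ref{lem:onestep} and \ref{lem:kurt} give
$\kur(P_\beta)\le40$ for every $\beta<\beta_c$.}
\end{REM}

\section{Convergence to super-Brownian motion}\label{sec:sbm}

The following is an approximate lattice version of \eqref{eq:loglaplace}.

\begin{PRP}\label{prop:laplace}
Assume Conditions \ref{cond:proj} and \ref{cond:small}. Let $\beta<\beta_c$ and
$\chi=\chi(\beta)$. Let $f:\Z^d\to[0,2]$, and put $b=\chi^{-1}G_\beta*f$. Then,
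for an absolute constant $C_2\ge1$,
\[
\bigg|\chi\,\E_\beta\Big[1-\exp\Big(-\chi^{-2}\sum_{x\in\cC}
\big(f(x)+\tfrac12b(x)^2\big)\Big)\Big]-b(o)\bigg|
\le C_2(\lambda+\chi^{-1}).
\]
\end{PRP}
\begin{proof}
Explore the cluster of $g=o$ under $\P_\Lambda$, as in Lemma
\ref{lem:explore}, and consider the non-negative process
\[
U_t=\chi^{-2}\Big(\sum_{y\in\Lambda}f(y)m_y(t)
+\frac12\sum_{x\in A_t}b(x)^2\Big).
\]
Its final value $U_\infty$ is the sum appearing in the statement, with $\cC$
the cluster in $\Lambda$. Its increments are
$I_t=(\omega_t-\pi_t)a_t+\omega_tc_t$, where
\[
a_t=\chi^{-2}\sum_yf(y)d_t(y),\qquad c_t=b(w_t)^2/(2\chi^2).
\]
Put $|d_t|=\sum_yd_t(y)$. Since $0\le d_t(y)\le G_\beta(y-w_t)$ and
$0\le f\le2$, we have $0\le a_t\le b(w_t)/\chi\le2/\chi$ and
$b(w_t)/\chi-a_t\le2\chi^{-2}(\chi-|d_t|)$. Therefore
\[
0\le c_t-a_t^2/2\le4\chi^{-3}(\chi-|d_t|).
\]
Theorem \ref{thm:triangle} at $\beta=0$ gives $\beta_c\le2$. So by Lemma
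\ref{lem:explore}(c), $\pi_t\le4/|\cN|\le4\lambda$. A Taylor expansion, with
absolute implied constants, now gives
\begin{align*}
\E[e^{-I_t}\mid\cF_t]-1
&=-\pi_tc_t+\tfrac12\pi_t(1-\pi_t)a_t^2+O(\pi_t\chi^{-3})\\
&=O\Big(\pi_t\big[\chi^{-3}(\chi-|d_t|)+\lambda\chi^{-2}+\chi^{-3}\big]\Big).
\end{align*}
Multiply by $e^{-U_t}\le1$, sum over $t$, and use $\E\sum_t\pi_t\le\chi$ from
Lemma \ref{lem:explore}(b). This yields
\begin{equation}\label{eq:telescope}
\chi\big|\E e^{-U_\infty}-e^{-U_0}\big|
\le C\Big(1-\chi^{-2}\,\E\sum_t\pi_t|d_t|+\lambda+\chi^{-1}\Big).
\end{equation}

Every edge from $\cC$ to $\Lambda\setminus\cC$ is examined exactly once, with
$w_t$ as its outer endpoint. Lemma \ref{lem:explore}(c) therefore gives
\[
\E\sum_t\pi_t|d_t|\ge\frac\beta{|\cN|}\,\E\sum_t\sum_y\zeta_{w_ty}
=\beta V_\Lambda(\beta).
\]
Let $\Lambda\uparrow\Z^d$. By \eqref{eq:V}, together with
$\beta\ge1-\chi^{-1}$ and $T\le C_1\lambda$, the limit superior of the right
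side of \eqref{eq:telescope} is $O(\lambda+\chi^{-1})$. Moreover
$U_0\to b(o)/\chi+b(o)^2/(2\chi^2)$, so $\chi(1-e^{-U_0})$ tends to
$b(o)+O(\chi^{-1})$.
\end{proof}

In the rest of this section, limits are taken along a sequence as in Theorem
\ref{thm:sbm}. By Theorem \ref{thm:models}(a), Condition \ref{cond:proj} holds
and $\lambda\to0$. Its proof also shows that $\kur(J)\le3$. Let $\rho_\beta$ be
the law of $x/r$ when $x$ has law $G_\beta/\chi(\beta)$, so that
$\chi(\beta)\,\E_\beta X^\beta=\rho_\beta$.

\begin{LEM}\label{lem:clt}
$\rho_\beta\to\rho$ weakly.
\end{LEM}
\begin{proof}
Fix $R\ge4$. Since $\beta\ge1-1/\chi(\beta)$, eventually $\beta>1-1/R$. By
continuity there is then a $\beta^-<\beta$ with
$\beta=\beta^-+(1-1/R)/\chi(\beta^-)$. Lemma \ref{lem:onestep} gives
\[
P_\beta\le(1+\kappa)\Geo_R(P_{\beta^-}),\qquad \kappa\le RC_1\lambda\to0.
\]
So the total variation distance between $P_\beta$ and $\Geo_R(P_{\beta^-})$
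tends to zero. Write $\sigma=\sigma(P_\beta)$. By Remark \ref{rem:kurt} and
Lemma \ref{lem:kurt}, $\sigma^2/\sigma^2(P_{\beta^-})\to R$.

The covariance matrix of $P_{\beta^-}$ is scalar and its kurtosis is at most
$40$. Hence for fixed $k\in\R^d$,
\[
\hat P_{\beta^-}(k\sqrt d/\sigma)=1-(1+o(1))\frac{|k|^2}{2R}+O(R^{-2}).
\]
The transform of $\Geo_R(P)$ is $\hat P/(1+(R-1)(1-\hat P))$. Therefore, for
$R$ large depending on $k$,
\[
\limsup\big|\hat P_\beta(k\sqrt d/\sigma)-\hat\rho(k)\big|\le C(k,d)/R.
\]
Now let $R\to\infty$.

It remains to remove the factor $J$ from $P_\beta$. We have
$\sigma^2=\sigma^2(J)+dr^2$ and $\sigma^2(J)\le\sigma^2(P_{\beta^-})$. As $R$
was arbitrary, $\sigma^2(J)=o(\sigma^2)$, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sbm}]
Write $\chi=\chi(\beta)$. Let $\psi:\R^d\to[1/2,3/2]$ be continuous, and let
$u$ be as in \eqref{eq:loglaplace}. Comparison with $\psi\equiv3/2$ gives
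$0\le u\le1$, and $u$ is continuous by \eqref{eq:loglaplace}. So $f=\psi-u^2/2$
is continuous, takes values in $[0,3/2]$, and satisfies $\rho*f=u$.

By Lemma \ref{lem:clt}, the uniformly bounded functions $b_\beta=\rho_\beta*f$
converge to $u$ locally uniformly. Hence
\[
\chi\,\E_\beta X^\beta(|b_\beta^2-u^2|)=\rho_\beta(|b_\beta^2-u^2|)\to0.
\]
Applying Proposition \ref{prop:laplace} to $x\mapsto f(x/r)$, we conclude that
\begin{equation}\label{eq:LFconv}
\chi\,\E_\beta\big[1-e^{-X^\beta(\psi)}\big]\to u(o)
=\N_o\big[1-e^{-\bar X(\psi)}\big].
\end{equation}

Define finite measures on $\mathcal M_F(\R^d)$ by
\begin{align*}
\nu_\beta(d\mu)&=(1-e^{-\mu(1)/2})\,\chi\,\P_\beta(X^\beta\in d\mu),\\
\nu(d\mu)&=(1-e^{-\mu(1)/2})\,\N_o(\bar X\in d\mu).
\end{align*}
Since $\chi\E_\beta X^\beta=\rho_\beta$ is tight, the measures $\nu_\beta$ have
bounded mass and are tight by Markov's inequality.

Let $\varphi:\R^d\to[0,1]$ be continuous, and let $t\in[0,1/2]$. Apply
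\eqref{eq:LFconv} to $\psi=1+t\varphi$ and to $\psi=1/2+t\varphi$, and
subtract. This shows that every limit point $\nu'$ of $\nu_\beta$ satisfies
\[
\int e^{-\mu(1)/2-t\mu(\varphi)}\,d\nu'
=\int e^{-\mu(1)/2-t\mu(\varphi)}\,d\nu.
\]
By analyticity this extends to all $t\ge0$. So $e^{-\mu(1)/2}\nu'$ and
$e^{-\mu(1)/2}\nu$ have the same Laplace functional, and $\nu'=\nu$. Thus
$\nu_\beta\to\nu$. As $\nu(\mu(1)=\epsilon)=0$, we may restrict to
$\{\mu(1)>\epsilon\}$ and divide by $1-e^{-\mu(1)/2}$.
\end{proof}

\section{Continuity of the phase transition}\label{sec:cont}

In this section we prove Theorem \ref{thm:cont}. We use the notation of Section
\ref{sec:ineq} on the graph $\Lambda^h$, with the extra vertex $g$ as root. By
monotonicity and translation invariance, $m_x\le M(\beta,h)$ for every
$x\in\Lambda$. By Lemma \ref{lem:glue}(a),
$\partial_hm_x=\sum_{y\in\Lambda}\Psi_{xy}$.

\begin{LEM}\label{lem:mag}
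(a) For $\beta\ge0$ and $h>0$,
$M(\beta,h)\ge\frac12\P_\beta(|\cC|\ge1/h)$.\\
(b) For $\beta<\beta_c$ and $h\ge0$,
\[
M(\beta,h)\le(q-1)\chi(\beta)h+(2-q)\,\E_\beta\big[1-e^{-h|\cC|}\big].
\]
\end{LEM}
\begin{proof}
(a) The edges inside $\Lambda$ have a law that dominates $\P_\Lambda$. Given
these edges, a cluster of $n$ sites is joined to $g$ with probability
$(e^{qhn}-1)/(e^{qhn}-1+q)$. This is at least $1/2$ when $hn\ge1$.

(b) Let $o\in A\subset\Lambda$. The probability under $\P_{\Lambda^h}$ that
$\cC(o)=A$ equals $Z_{\Lambda^h-A}/Z_{\Lambda^h}$ times a factor that does not
depend on $h$. By Lemma \ref{lem:glue}(a), the logarithmic derivative of this
ratio in $h$ is
\[
\sum_{x\in\Lambda\setminus A}\big(1+s\tau_{\Lambda^h-A}(x,g)\big)
-\sum_{x\in\Lambda}\big(1+s\tau_{\Lambda^h}(x,g)\big)\le-|A|.
\]
So the probability is at most $e^{-h|A|}\P_\Lambda(\cC=A)$. Hence
$\sum_yF_{oy}\le\E_\Lambda[|\cC|e^{-h|\cC|}]$, and \eqref{eq:Psibound} gives
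\[
\partial_hm_o\le s\chi(\beta)+(1-s)\,\E_\Lambda\big[|\cC|e^{-h|\cC|}\big].
\]
Integrate in $h$ and let $\Lambda\uparrow\Z^d$.
\end{proof}

\begin{LEM}\label{lem:extrap}
Let $\beta\le\beta'$, $h\ge0$ and $\mu>0$. If
$M(\beta,h+(\beta'-\beta)\mu)<\mu$, then $M(\beta',h)\le\mu$.
\end{LEM}
\begin{proof}
Let $m^*=\max_{x\in\Lambda}m_x$. Summing \eqref{eq:Kderiv} over the edges of
$\Lambda$ gives $\partial_\beta m_x\le m^*\partial_hm_x$. Move along the line
$t\mapsto(\beta+t,\ h+(\beta'-\beta-t)\mu)$ for $0\le t\le\beta'-\beta$. Along
it, $dm_x/dt\le(m^*-\mu)\partial_hm_x$. Initially $m^*<\mu$, and while this
holds every $m_x$ is non-increasing. So it holds throughout. Let
$\Lambda\uparrow\Z^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cont}]
Put $a=2-q\in(0,1]$. Our last requirements on $\lambda_0$ are
$C_2\lambda_0\le1/8$ and $C_1\lambda_0\le1/15$. By Condition
\ref{cond:smaller}, $C_1\lambda\le a/15$.

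(b) Let $\beta<\beta_c$ satisfy $\chi=\chi(\beta)\ge8C_2$, and put
$h_0=\frac32\chi^{-2}$. Proposition \ref{prop:laplace} with $f\equiv1$ gives
$\chi\E_\beta[1-e^{-h_0|\cC|}]\le5/4$. So by Lemma \ref{lem:mag}(b),
\[
M(\beta,h_0)\le\frac1\chi\Big(\frac32-\frac a4\Big)
<\mu:=\frac1\chi\Big(\frac32-\frac a5\Big).
\]
By Theorem \ref{thm:triangle},
\[
(\beta_c-\beta)\mu\le\frac{3/2-a/5}{(1-a/15)\chi^2}\le h_0-\frac a{10\chi^2}.
\]
If $t\le a/(30\chi)$ and $h\le a/(20\chi^2)$, then
$h+(\beta_c+t-\beta)\mu\le h_0$. Lemma \ref{lem:extrap} then gives
\[
M(\beta_c+t,h)\le\mu\le3/(2\chi).
\]
Given $(t,h)\ne(0,0)$, put $\epsilon=\max\{30t/a,\sqrt{20h/a}\}$. If
$\epsilon\le1/(8C_2)$, choose $\beta$ with $\chi(\beta)=1/\epsilon$ to get
$M(\beta_c+t,h)\le3\epsilon/2$. Otherwise $M\le1\le8C_2\epsilon$. As
$M(\beta_c,0)=0$, this proves (b).

(a) Letting $h\downarrow0$ in (b) and Lemma \ref{lem:mag}(a) gives
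$\theta^0(\beta_c+t)\le2Ct/a$ for all $t>0$. By Proposition
\ref{prop:known}(a),
\begin{equation}\label{eq:thetaupper}
\theta^1(\beta_c+t)\le2Ct/a\qquad\text{for all }t\ge0.
\end{equation}
Take $t=0$ and use Proposition \ref{prop:known}(a) again.

(c) The estimate on $\theta^1$ follows from \eqref{eq:thetaupper} and
Proposition \ref{prop:known}(b). Part (b) and Lemma \ref{lem:mag}(a) give the
upper bound on $M(\beta_c,h)$, and also
$\P_{\beta_c}(|\cC|\ge n)\le C'n^{-1/2}$ for some $C'\ge1$.

For the lower bound on the tail, choose $\beta<\beta_c$ with
$\chi=\chi(\beta)=4C'\sqrt n$. Then
\[
\E_\beta[|\cC|;\,|\cC|<n]\le\sum_{k<n}C'k^{-1/2}\le\chi/2.
\]
Theorem \ref{thm:ineq}(d) gives $\E_\beta|\cC|^2\le\chi^3$. So by
Cauchy--Schwarz,
\[
\P_{\beta_c}(|\cC|\ge n)\ge\P_\beta(|\cC|\ge n)
\ge\frac{(\chi/2)^2}{\chi^3}=\frac1{16C'\sqrt n}.
\]
The lower bound on $M(\beta_c,h)$ now follows from Lemma \ref{lem:mag}(a).
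\end{proof}

\section{Verifying the conditions for spread-out and nearest-neighbour models}
\label{sec:models}

We prove Theorem \ref{thm:models}. In both cases we use the bounds
$\lambda\le\max_zJ^\Pi(z)$ and
$\kur(P)\le\max_{z\in\operatorname{supp}P}|z|^2/\sigma^2(P)$. The uniform
measure on $\{-\ell,\dots,\ell\}^k$ has second moment at least $k\ell^2/3$, and
removing the origin only increases it.

\medskip\noindent\textbf{The spread-out model.}
Let $\Pi$ be the projection on the first seven coordinates. For Condition
\ref{cond:proj}(i), let $\tilde U$ act as $U$ on these coordinates and as the
identity on the others. By the remarks above, $\kur(J^\Pi)\le3$ and
$\kur(J)\le3$. Finally
\[
\lambda\le\frac{(2L+1)^{d-7}}{(2L+1)^d-1}\le2(2L+1)^{-7}.
\]

\medskip\noindent\textbf{The nearest-neighbour model.}
Let $N_\ell=((2\ell+1)^7-1)/2$. For $d\ge2N_1^2$, let $\ell$ be the largest
integer with $2N_\ell^2\le d$, and put $N=N_\ell$. Then $N\ge c\sqrt d$ for an
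absolute constant $c>0$. List the non-zero points of $\{-\ell,\dots,\ell\}^7$
as $\pm z_1,\dots,\pm z_N$.

Write $d=kN+j$ with $0\le j<N$. Label $kN$ of the standard basis vectors of
$\Z^d$ as $e_{i,l}$, where $i\le N$ and $l\le k$. Define $\Pi e_{i,l}=z_i$, and
let $\Pi$ send the other $j$ basis vectors to $0$. If $U$ is a signed
permutation and $Uz_i=\pm z_{i'}$, put $\tilde Ue_{i,l}=\pm e_{i',l}$ with the
same sign, and let $\tilde U$ fix the other basis vectors. This verifies
Condition \ref{cond:proj}(i).

The measure $J^\Pi$ puts mass $j/d\le1/(2N)$ at the origin, and mass
$k/(2d)\le1/(2N)$ at each $\pm z_i$. Hence $\kur(J^\Pi)\le6$, and
$\lambda\le1/(2N)=O(d^{-1/2})$.

\medskip\noindent
The remaining assertions follow by comparing these bounds on $\lambda$ with
Conditions \ref{cond:small} and \ref{cond:smaller}.\qed

\end{document}
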